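\documentclass[11pt]{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode,colorlinks=true,linkcolor=blue!60!black,urlcolor=blue!60!black,citecolor=blue!60!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}

\title{Decomposing graphs into $4.5n$ cycles and edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kim and, independently, OpenAI recently proved the conjecture of Erd\H{o}s and Gallai that every $n$-vertex graph decomposes into $O(n)$ cycles and edges. We show that $4.5(n-1)$ cycles and edges always suffice. The constant is within a factor of three of the best possible one. We also show that every Eulerian graph on $n$ vertices decomposes into at most $3.95(n-1)$ cycles. The proof is elementary and does not use the earlier linear bounds.
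\end{abstract}

\section{Introduction}\label{sec:intro}

How economically can the edge set of a graph be split into cycles? Cycles alone are enough exactly when the graph is \emph{Eulerian}, by which we mean that it has no vertex of odd degree. According to a conjecture of Haj\'os (see~\cite{lovasz}), $\lfloor(n-1)/2\rfloor$ cycles should then suffice, where $n$ is the number of vertices. In other graphs, some edges have to be left over as single edges. Erd\H{o}s and Gallai (see~\cite{egp}) conjectured that the total number of cycles and single edges can always be kept linear in $n$. This was proved in 2026 by Kim~\cite{kim} and, independently, by OpenAI~\cite{oai}. Both results are stated with an unspecified absolute constant, and Kim~\cite[Section~7]{kim} points to the following problem.

\begin{problem}\label{prob:constant}
Determine the smallest $C$ such that, for all $n$, every $n$-vertex graph decomposes into at most $Cn$ cycles and edges.
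\end{problem}

Examples of Erd\H{o}s~\cite{erdos83} show that $C\geq 3/2$, and Haj\'os' conjecture would give equality. Sharp constants are known for several relaxations. By a theorem of Lov\'asz~\cite{lovasz}, $n/2$ parts suffice if paths are allowed as well as cycles. If the parts may overlap, then $n-1$ cycles and edges suffice by a theorem of Pyber~\cite{pyber}, and $\lfloor(n-1)/2\rfloor$ cycles suffice for Eulerian graphs by a theorem of Fan~\cite{fan}. For decompositions into cycles and edges, Gir\~ao, Granet, K\"uhn and Osthus~\cite{ggko} obtained the bound $(3/2+o(1))n$ under the assumption that the minimum degree is linear in $n$.

We prove that $C\leq 9/2$, which solves Problem~\ref{prob:constant} up to a factor of three.

\begin{theorem}\label{thm:main}
Every graph on $n\geq 1$ vertices decomposes into at most $4.5(n-1)$ cycles and edges.
\end{theorem}

The main step is the following bound towards Haj\'os' conjecture.

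\begin{theorem}\label{thm:euler}
Every Eulerian graph on $n\geq 1$ vertices decomposes into at most $3.95(n-1)$ cycles.
\end{theorem}

\subsection{Previous bounds and our approach}

The greedy removal of long cycles gives the bound $O(n\log n)$. It was lowered to $O(n\log\log n)$ by Conlon, Fox and Sudakov~\cite{cfs} and to $O(n\log^*n)$ by Buci\'c and Montgomery~\cite{bm}. The two proofs of the linear bound both rely on expansion. Kim~\cite{kim} removes cycles which lower a potential function of the degrees. When none is left, he finds a subgraph of polynomial minimum degree whose removal nearly isolates many vertices, and he decomposes it with the help of sublinear expanders. The proof in~\cite{oai} splits the graph into expanding pieces, identifies pairs of vertices and applies induction.

We keep two ideas from these proofs. As in~\cite{kim}, cycles are paid for by a potential function of the degrees, and as in~\cite{oai}, we use induction on the number of vertices. However, expansion arguments take effect only for very large degrees, and we replace them by counting arguments which hold for all degrees.

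Our first ingredient says that a small number of cycles cover almost all edges inside a large set of vertices. It plays the role of the cover-down step in iterative absorption (see~\cite{bklo}).

\begin{theorem}\label{thm:cover}
Every graph $G$ on $n$ vertices has a set $Z\subseteq V(G)$ and a family of edge-disjoint cycles with the following property. If $k$ is the number of these cycles and $m$ is the number of edges of $G-Z$ which lie on none of them, then
$$k+\frac m2+4.45\lvert Z\rvert\leq 2.95n.$$
\end{theorem}

The edges inside $Z$ are handled by induction. The other remaining edges form an almost bipartite graph, which we decompose directly. This gives Theorem~\ref{thm:euler}.

Any graph can be made Eulerian by deleting a forest, so Theorem~\ref{thm:euler} already gives $C\leq 4.95$. Our second ingredient shows that a minimal counterexample to Theorem~\ref{thm:main} can be made Eulerian by deleting far fewer edges.

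\begin{theorem}\label{thm:parity}
Let $G$ be a $2$-connected graph on $n\geq 13$ vertices. Suppose that, for every $X\subseteq V(G)$ with $\lvert X\rvert\geq 2$, at most $\lvert X\rvert-2$ components of $G-X$ have at most $11$ vertices. Then $G$ can be made Eulerian by deleting at most $\frac{13}{24}(n-1)$ edges.
\end{theorem}

Section~\ref{sec:outline} derives Theorems~\ref{thm:main} and~\ref{thm:euler} from these ingredients and sketches the remaining proofs. Section~\ref{sec:prelim} states the three classical theorems on which the paper depends. Section~\ref{sec:counting} develops a method for counting the cycles obtained from closed walks. Theorems~\ref{thm:cover} and~\ref{thm:parity} are proved in Sections~\ref{sec:cover} and~\ref{sec:parity}, and Section~\ref{sec:conclusion} discusses what remains open.

\subsection{Notation}

Graphs are finite and have no loops or parallel edges. Eulerian graphs need not be connected. We write $f(G)$ for the least number of parts in a partition of $E(G)$ into cycles and single edges. For Eulerian $G$, we write $c(G)$ for the least number of parts in a partition of $E(G)$ into cycles. The order and the size of $G$ are denoted by $\lvert G\rvert$ and $e(G)$. If the edges carry weights $w$, then $w(F)$ is the total weight of the edges of a subgraph $F$.

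\section{Proof of the main theorems and outline}\label{sec:outline}

\subsection{The induction}

Besides Theorems~\ref{thm:cover} and~\ref{thm:parity}, we need the following lemma, which is proved in Section~\ref{sec:counting}.

\begin{lemma}\label{lem:near}
Let $G$ be an Eulerian graph on $n\geq 1$ vertices. Suppose that $V(G)$ is split into two parts, and that at most $m$ edges have both ends in the same part. Then $c(G)\leq n-1+m/2$.
\end{lemma}

Removing cycles for as long as possible splits any graph into an Eulerian graph and a forest. So Lemma~\ref{lem:near} gives
\begin{equation}\label{eq:bip}
f(G)\leq 2(\lvert G\rvert-1)\qquad\text{if $G$ is bipartite.}
\end{equation}
As every cycle has at least three edges, the same splitting shows that every graph $G$ on $n\geq 1$ vertices satisfies
\begin{equation}\label{eq:small}
f(G)\leq\frac{e(G)+2(n-1)}{3}\leq\frac{n+4}{6}\,(n-1).
\end{equation}

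\begin{proof}[Proof of Theorem~\ref{thm:euler}]
We first show by induction on $n$ that $c(G)\leq 3.95n$ for every Eulerian graph $G$ on $n$ vertices. This is trivial for $n=0$. For $n\geq 1$, take $Z$, $k$ and $m$ from Theorem~\ref{thm:cover}, and note that $\lvert Z\rvert<n$. Let $G'$ be the Eulerian graph left after deleting the edges of the $k$ cycles. Split $G'[Z]$ into an Eulerian graph $G_0$ and a forest.

By induction, $c(G_0)\leq 3.95\lvert Z\rvert$. The graph $G'-E(G_0)$ is Eulerian. It has at most $\lvert Z\rvert$ edges inside $Z$ and $m$ edges inside $V(G)\setminus Z$. By Lemma~\ref{lem:near},
$$c(G)\leq k+3.95\lvert Z\rvert+n+\frac{m+\lvert Z\rvert}{2}=n+\Big(k+\frac m2+4.45\lvert Z\rvert\Big)\leq 3.95n.$$

Now apply this bound to $q$ copies of $G$ which share one vertex and are otherwise disjoint. Every cycle lies in a single copy, so $q\,c(G)\leq 3.95(q(n-1)+1)$. Letting $q\to\infty$ gives $c(G)\leq 3.95(n-1)$.
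\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n=\lvert G\rvert$. By~\eqref{eq:small}, we may assume that $n\geq 13$. If $G$ is not $2$-connected, then it is the union of two graphs of smaller order which share at most one vertex, and we apply the induction hypothesis to both. So assume that $G$ is $2$-connected.

Suppose that there is a set $X$ with $\lvert X\rvert\geq 2$ such that $G-X$ has $q\geq\lvert X\rvert-1$ components with at most $11$ vertices. Let $D$ be the union of their vertex sets. By~\eqref{eq:small}, these components decompose into at most $2.5(\lvert D\rvert-q)$ cycles and edges in total. By~\eqref{eq:bip}, the edges between $X$ and $D$ decompose into at most $2(\lvert X\rvert+\lvert D\rvert-1)\leq 2\lvert D\rvert+2q$ cycles and edges. Thus $f(G)\leq f(G-D)+4.5\lvert D\rvert$, and we are done by induction.

If there is no such set $X$, then Theorems~\ref{thm:parity} and~\ref{thm:euler} give
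$$f(G)\leq\Big(\frac{13}{24}+3.95\Big)(n-1)\leq 4.5(n-1).$$
This proves Theorem~\ref{thm:main}.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:cover}}

We choose a random set $B$ containing about one seventh of the vertices, and we let $A=V(G)\setminus B$. The aim is to remove all edges of $H=G[A]$. We may remove a cycle at cost $1$, give up on an edge at cost $1/2$, or add a vertex of $A$ to $Z$ at cost $4.45$. The set $B$ is also part of $Z$.

At first we remove only cycles of $H$. A theorem of Bondy and Fan on cycles of large weight lets us divide the degrees of $H$ by a factor $K$, on average, at cost $\frac12\lvert A\rvert\ln K$. Emptying $H$ in this way would cost a logarithmic factor, so we stop at $K=50$. A typical vertex of $A$ then has many more neighbors in $B$ than in $H$.

From then on we also use cycles which link the edges of a matching of $H$ through vertices of $B$. The number of edges of $H$ on such a cycle is governed by the size of the matching and by the degrees into $B$, so it stays large as $H$ becomes sparse. If $H$ has no large matching, then the Tutte--Berge formula supplies a small set of vertices which is worth adding to $Z$.

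\subsection{Outline of the proof of Theorem~\ref{thm:parity}}

Suppose that $\tau$ edges must be deleted to make $G$ Eulerian. By duality, there are $2\tau$ pairwise non-crossing cuts which use each edge at most twice. They correspond to the edges of a tree, and the vertices of $G$ are distributed among the nodes of this tree. If every node received a vertex, then we would have $2\tau\leq n-1$. We use the assumptions on $G$ to charge all but $(n-1)/12$ of the empty nodes to nodes which receive several vertices.

\section{Preliminaries}\label{sec:prelim}

The first result we need is a weighted form of the Erd\H{o}s--Gallai theorem on long cycles.

\begin{theorem}[Bondy and Fan~\cite{bf}]\label{thm:bf}
Every $2$-edge-connected graph $H$ with at least three vertices and with nonnegative edge weights $w$ has a cycle of weight at least $2w(H)/(\lvert H\rvert-1)$.
\end{theorem}

\begin{lemma}\label{lem:weight}
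Let $t\geq 0$, and let $H$ be a graph with at least one vertex and with nonnegative edge weights $w$. If every cycle has weight at most $t$ and every edge has weight at most $t/2$, then $w(H)\leq t(\lvert H\rvert-1)/2$.
\end{lemma}

\begin{proof}
Every block $F$ of $H$ satisfies $w(F)\leq t(\lvert F\rvert-1)/2$. This follows from Theorem~\ref{thm:bf} if $\lvert F\rvert\geq 3$, and it is immediate otherwise. The numbers $\lvert F\rvert-1$ sum to at most $\lvert H\rvert-1$.
\end{proof}

We use the Tutte--Berge formula in the following form (see~\cite[Chapter~24]{schrijver}).

\begin{theorem}[Tutte--Berge formula~\cite{berge}]\label{thm:tb}
Let $\nu$ be the size of a largest matching of a graph $H$. Then there is a set $Y\subseteq V(H)$ such that $\nu=\lvert Y\rvert+\sum_F\lfloor\lvert F\rvert/2\rfloor$, where $F$ runs over the components of $H-Y$.
\end{theorem}

Call a set of vertices \emph{odd} if it contains an odd number of vertices of odd degree. A set \emph{separates} two vertices if it contains exactly one of them. The last result is the min--max theorem for $T$-joins and $T$-cuts, where $T$ is the set of vertices of odd degree (see~\cite[Chapter~29]{schrijver}).

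\begin{theorem}[Edmonds and Johnson~\cite{ej}, Lov\'asz~\cite{lovasz75}]\label{thm:cuts}
Let $G$ be a connected graph, and let $\tau$ be the least number of edges whose deletion makes $G$ Eulerian. Then there is a family of $2\tau$ odd sets, not necessarily distinct, such that the ends of each edge are separated by at most two members of the family.
\end{theorem}

\section{Counting the cycles of closed walks}\label{sec:counting}

In this section, we bound the number of pieces into which closed walks in a bipartite graph can be split. We apply the bound twice, first to prove Lemma~\ref{lem:near} and then to find cycles through many edges of a matching.

Let $\Gamma$ be a bipartite graph whose parts $P$ and $Q$ are each linearly ordered. A \emph{closed walk} is a cyclic sequence $z_1z_2\cdots z_\ell$ with $\ell\geq 2$ in which consecutive vertices are adjacent. Its \emph{steps} are the ordered pairs $(z_i,z_{i+1})$, and its \emph{turns} are the triples $(z_{i-1},z_i,z_{i+1})$, with indices modulo $\ell$. We say that $(p,z,q)$ is a turn \emph{at} $z$, and we call it a \emph{descent} if $q\leq p$.

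If a closed walk visits a vertex $z$ twice, with turns $(p,z,q)$ and $(p',z,q')$, then we can \emph{split} it at $z$ into two closed walks. The two turns are replaced by $(p,z,q')$ and $(p',z,q)$. All steps and all other turns are kept. Repeated splitting ends with closed walks which repeat no vertex.

\begin{lemma}\label{lem:split}
Suppose that a nonempty family of closed walks in $\Gamma$ has $D_P$ descents at vertices of $P$ and $D_Q$ descents at vertices of $Q$. Then any sequence of splits contains at most $D_Q-1$ splits at vertices of $P$, and it results in at most $D_P+D_Q-1$ closed walks.
\end{lemma}

\begin{proof}
A split at $z$ changes only turns at $z$. It raises the number of descents by at most one, since a rise by two would require $p<q\leq p'<q'\leq p$.

Suppose that we start with $c_0\geq 1$ closed walks and make $s_P$ splits in $P$ and $s_Q$ splits in $Q$. We end with $c_0+s_P+s_Q$ closed walks. Each of them has a descent at a vertex of $Q$, because its vertices in $P$ cannot increase all the way around. Hence
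$$c_0+s_P+s_Q\leq D_Q+s_Q,$$
that is, $s_P\leq D_Q-c_0$. By symmetry, $s_Q\leq D_P-c_0$. So the final number of closed walks is at most $D_P+D_Q-c_0$.
\end{proof}

To prove Lemma~\ref{lem:near}, we cover the edges by closed walks with at most one descent at each vertex. We obtain them from the standard balanced orientation given by pairing consecutive edges.

\begin{proof}[Proof of Lemma~\ref{lem:near}]
We may assume that $G$ has an edge. Subdivide each edge inside a part by a new vertex, and put this vertex into the other part. This gives a bipartite Eulerian graph $\Gamma$ with at most $m$ new vertices. Order its two parts arbitrarily.

At each vertex $z$ with neighbors $z_1<\dots<z_{2d}$, pair the edge $zz_{2i-1}$ with the edge $zz_{2i}$ for $1\leq i\leq d$. These pairs link the edges of $\Gamma$ into closed trails, and we orient each trail cyclically. Then $\{z_{2i-1},z_{2i}\}$ consists of an in-neighbor $p_i$ and an out-neighbor $q_i$ of $z$. At a new vertex we have $d=1$. By reversing all edges if necessary, we may assume that $q_1<p_1$ holds for at most $m/2$ new vertices.

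Now, at each vertex $z$, let the edge from $p_i$ be followed by the edge to $q_{i+1}$, where $q_{d+1}=q_1$. This defines closed walks which together use each edge of $\Gamma$ exactly once. As $p_i<q_{i+1}$ for $i<d$, there is at most one descent at each vertex. There are at most $m/2$ descents at new vertices, and so at most $n+m/2$ in total. By Lemma~\ref{lem:split}, splitting gives at most $n-1+m/2$ closed walks which repeat no vertex. They also repeat no edge, so they are cycles. Suppressing the new vertices gives the required decomposition of $G$.
\end{proof}

For the second application, we need the following fact about random orders. We say that a pair $(b,b')$ \emph{links} two sets $X$ and $Y$ if $b\in X$ and $b'\in Y$, or $b\in Y$ and $b'\in X$. The \emph{cyclic successor} of an element of a finite ordered set is the next larger element, or the least element if there is no larger one.

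\begin{lemma}\label{lem:alternate}
Let $X$ and $Y$ be nonempty finite sets. For each linear order of $X\cup Y$, we can choose a nonempty set $N\subseteq X\cup Y$ so that the following statements hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item\label{alt:link} If $b\in N$ and $b'$ is its cyclic successor in $N$, then $(b,b')$ links $X$ and $Y$.
\item\label{alt:size} For a uniformly random order, the expectation of $\lvert N\rvert(1/\lvert X\rvert+1/\lvert Y\rvert)$ is at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b^+$ for the cyclic successor of $b$ in $X\cup Y$, and let $N$ be the set of elements $b$ for which $(b,b^+)$ links $X$ and $Y$. Thus $b\notin N$ exactly when $b$ and $b^+$ both lie in $X\setminus Y$ or both lie in $Y\setminus X$. In particular, $N$ is nonempty. If $b$ and $b'$ are as in~\ref{alt:link}, then either $b'=b^+$, or $b'$ and $b^+$ both lie in $X\setminus Y$ or both lie in $Y\setminus X$. This gives~\ref{alt:link}.

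Let $x=\lvert X\rvert$, $y=\lvert Y\rvert$ and $z=\lvert X\cup Y\rvert$. Each of the $z-y$ elements of $X\setminus Y$ lies outside $N$ with probability $(z-y-1)/(z-1)\leq(z-y)/z$, and a similar bound holds for $Y\setminus X$. So the expectation of $\lvert N\rvert$ is at least
$$z-\frac{(z-x)^2+(z-y)^2}{z}=\frac{2xy}{x+y}+(x+y-z)\Big(1-\frac{x^2+y^2}{z(x+y)}\Big).$$
The last product is nonnegative, as $\max\{x,y\}\leq z\leq x+y$. This gives~\ref{alt:size}.
\end{proof}

Let $B$ be a set of vertices of a graph $G$, and let $M$ be a matching of $G-B$. An \emph{$M$-cycle} is a cycle each of whose edges lies in $M$ or joins $V(M)$ to $B$. It \emph{crosses} a vertex $v\in V(M)$ if it contains the edge of $M$ at $v$. It \emph{touches} $v$ if it contains $v$ but not this edge. The next lemma will give an $M$-cycle which crosses many vertices and touches few. Its purpose is similar to that of~\cite[Lemma~4.1]{kim}, where disjoint paths of length two are linked into a cycle by a different argument.

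\begin{lemma}\label{lem:matching}
Let $G$, $B$ and $M$ be as above. Suppose that each $v\in V(M)$ has $r_v\geq 1$ neighbors in $B$ and is given a number $\pi_v\geq 0$. Define the \emph{gain} of an $M$-cycle $C$ to be
$$\sum_{C\text{ crosses }v}\frac1{r_v}-\sum_{C\text{ touches }v}\pi_v.$$
Let $t,\ell\geq 0$. Suppose that every $M$-cycle has gain at most $t$, and that $\pi_x+\pi_y+2/r_x+2/r_y\leq\ell$ for every $xy\in M$. Then
$$(2-t)\lvert M\rvert\leq(t+\ell)\lvert B\rvert.$$
\end{lemma}

\begin{proof}
We may assume that $M$ is nonempty. For a linear order of $B$ and an edge $e=xy\in M$, let $N_e$ be the set given by Lemma~\ref{lem:alternate} for the neighborhoods of $x$ and $y$ in $B$. By Lemma~\ref{lem:alternate}\ref{alt:size}, we can fix an order of $B$ with
\begin{equation}\label{eq:value}
\sum_{e=xy\in M}\lvert N_e\rvert\Big(\frac1{r_x}+\frac1{r_y}\Big)\geq 2\lvert M\rvert.
\end{equation}
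Order $M$ arbitrarily, and let $\Gamma$ be the bipartite graph with parts $M$ and $B$ in which the neighborhood of $e$ is $N_e$.

For adjacent vertices $p$ and $z$ of $\Gamma$, let the step $(p,z)$ be followed by $(z,q)$, where $q$ is the cyclic successor of $p$ among the neighbors of $z$. This rule permutes the ordered pairs of adjacent vertices, so it defines a family of closed walks. There is exactly one descent at each non-isolated vertex, and there are $\lvert N_e\rvert$ turns at each $e\in M$.

Each step belongs to exactly one turn at a vertex of $M$. For such a turn $(b,e,b')$, Lemma~\ref{lem:alternate}\ref{alt:link} allows us to write $e=vv'$ with $bv,v'b'\in E(G)$. We give the label $v$ to the step $(b,e)$ and the label $v'$ to the step $(e,b')$. Steps keep their labels when we split. At any time, the \emph{value} of a turn at $e=xy$ is $1/r_x+1/r_y$ if its two steps have different labels, and $-\pi_v$ if both have the label $v$. By~\eqref{eq:value}, the total value is initially at least $2\lvert M\rvert$.

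We split until no closed walk repeats a vertex. A split at a vertex of $B$ does not affect the values. A split at $e=xy$ replaces two turns with labels $(\alpha,\beta)$ and $(\alpha',\beta')$ by turns with labels $(\alpha,\beta')$ and $(\alpha',\beta)$. The total value can drop only if $(x,y)$ and $(y,x)$ are replaced by $(x,x)$ and $(y,y)$, and then it drops by at most $\ell$. By Lemma~\ref{lem:split}, we make at most $\lvert B\rvert$ splits at vertices of $M$, and we end with at most $\lvert M\rvert+\lvert B\rvert$ closed walks. Their total value is at least $2\lvert M\rvert-\ell\lvert B\rvert$.

Consider one of these closed walks. If it has only two steps and they have the same label, then its value is at most $0$. Otherwise, replace each turn $(b,e,b')$ with labels $(v,v')$ by $b\,v\,v'\,b'$ if $v\neq v'$, and by $b\,v\,b'$ if $v=v'$. As $M$ is a matching and the closed walk repeats no vertex, we obtain an $M$-cycle. Its gain equals the value of the closed walk. So each closed walk has value at most $t$, and $2\lvert M\rvert-\ell\lvert B\rvert\leq t(\lvert M\rvert+\lvert B\rvert)$.
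\end{proof}

\section{Covering the edges inside a large set}\label{sec:cover}

This section proves Theorem~\ref{thm:cover}. Put $\kappa=4.45$, and let $A$ and $B$ be disjoint sets of vertices. A \emph{position} is a pair $(H,R)$, where $H$ is a graph on $A$ and $R$ is a bipartite graph with parts $A$ and $B$. For $v\in A$, we write $h_v$ and $r_v$ for the degrees of $v$ in $H$ and in $R$. We allow three kinds of \emph{moves}.
\begin{enumerate}[label=\upshape(M\arabic*)]
\item\label{mv:cycle} Delete the edges of a cycle of $H\cup R$, at cost $1$.
\item\label{mv:edge} Delete one edge of $H$, at cost $1/2$.
\item\label{mv:vertex} Delete all edges of $H$ at one vertex of $A$, at cost $\kappa$.
\end{enumerate}
Let $\gamma(H,R)$ be the least total cost of a sequence of moves which deletes all edges of $H$. We prove three upper bounds on $\gamma(H,R)$, each from the previous one. They treat the stages of the procedure in reverse order.

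\subsection{Cycles through \texorpdfstring{$B$}{B}}

For an integer $j$, let $u(j)=1/\max\{j,5\}$. For integers $h,r\geq 0$, let
$$\psi(h,r)=\sum_{j=r-h+1}^{r}u(j),\qquad\text{and put}\qquad\Psi(H,R)=\sum_{v\in A}\psi(h_v,r_v).$$
As $u$ is positive and nonincreasing, $\psi$ is nonnegative, increasing in $h$ and nonincreasing in $r$. In particular, moves can lower $\Psi$ only by deleting edges of $H$.

\begin{lemma}\label{lem:sparse}
Every position satisfies $\gamma(H,R)\leq\frac52\Psi(H,R)+\frac32\lvert B\rvert$.
\end{lemma}

\begin{proof}
If $B$ is empty, then $\frac52\Psi(H,R)=e(H)$, and moves~\ref{mv:edge} suffice. So let $b=\lvert B\rvert\geq 1$, and define
$$g(y)=\int_0^y\min\Big\{\frac{2z}{15b},\frac25\Big\}\,dz\qquad(y\geq 0).$$
This is a convex increasing bijection of $[0,\infty)$. Its tangent at $3b$ gives $g(y)\geq\frac25(y-\frac32b)$. So it suffices to prove that
\begin{equation}\label{eq:goal}
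\Psi(H,R)=g(y)\qquad\text{implies}\qquad\gamma(H,R)\leq y.
\end{equation}
We use induction on $e(H)$. We may assume that $H$ has an edge, so that $y>0$. Put $t=g'(y)>0$. For $0\leq z\leq y$, we have $tz/y\leq g'(z)\leq t$. Hence
\begin{equation}\label{eq:g}
t\leq\frac25,\qquad tb\leq\frac{2y}{15},\qquad g(y)\leq ty\qquad\text{and}\qquad g(z)\geq\frac{tz^2}{2y}\quad(0\leq z\leq y).
\end{equation}

Suppose that some move of cost $a$ lowers $\Psi$ by at least $at$. Then $at\leq g(y)\leq ty$, so $a\leq y$. By convexity, the new value of $\Psi$ is at most $g(y)-at\leq g(y-a)$. The induction hypothesis now gives $\gamma(H,R)\leq a+(y-a)=y$. So we may assume the following.
\begin{equation}\label{eq:stuck}
\text{Each move of cost $a$ lowers $\Psi$ by less than $at$.}
\end{equation}
Write $q_v=r_v-h_v$. Applying~\eqref{eq:stuck} to the moves~\ref{mv:edge}, we get
\begin{equation}\label{eq:edge}
u(q_v+1)+u(q_{v'}+1)<\frac t2\leq\frac15\qquad\text{for all }vv'\in E(H).
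\end{equation}
In particular, $q_v\geq 5$ and $r_v\geq 6$ whenever $h_v\geq 1$. Let $M$ be a largest matching of $H$, and let $\nu=\lvert M\rvert$.

\begin{claim}\label{cl:nu}
$\nu\leq 23y/120$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:nu}]
Consider the deletion of an $M$-cycle of $H\cup R$. If it crosses $v$, then the term of $v$ in $\Psi$ drops by $\psi(h_v,r_v)-\psi(h_v-1,r_v-1)=1/r_v$. If it touches $v$, then this term grows by
$$\pi_v=\psi(h_v,r_v-2)-\psi(h_v,r_v)=u(q_v)+u(q_v-1)-u(r_v)-u(r_v-1)\geq 0.$$
With these numbers $\pi_v$, the gain of an $M$-cycle is exactly the drop in $\Psi$. By~\eqref{eq:stuck}, it is less than $t$. Moreover, each $v\in V(M)$ satisfies
$$\pi_v+\frac2{r_v}\leq u(q_v)+u(q_v-1)\leq 2.6\,u(q_v+1).$$
Indeed, $(u(q)+u(q-1))/u(q+1)$ equals $12/5$ for $q=5$, and it is at most $7/6+7/5<2.6$ for $q\geq 6$. By~\eqref{eq:edge}, we can apply Lemma~\ref{lem:matching} with $\ell=1.3t$. Together with~\eqref{eq:g}, this gives
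$$\nu\leq\frac{2.3\,tb}{2-t}\leq\frac{23}{16}\cdot\frac{2y}{15}=\frac{23y}{120},$$
as required.
\end{proof}

Let $Y$ be the set given by Theorem~\ref{thm:tb} for $H$. Apply the move~\ref{mv:vertex} to each vertex of $Y$, and let $\Psi'$ be the resulting value of $\Psi$.

\begin{claim}\label{cl:rest}
$\Psi'\leq t(\nu-\lvert Y\rvert)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:rest}]
The numbers $h_v$, $r_v$ and $q_v$ still refer to $(H,R)$. Let $\omega_v=\frac12(u(q_v+1)+u(q_v+2))$ if $h_v\geq 2$, and let $\omega_v=u(q_v+1)$ otherwise. Give each edge $vv'$ of $H$ the weight $w(vv')=\omega_v+\omega_{v'}$. By~\eqref{eq:edge}, each edge has weight less than $t/2$. The weight of a cycle of $H$ is the drop in $\Psi$ caused by its deletion, so it is less than $t$ by~\eqref{eq:stuck}.

Let $1\leq h\leq h_v$. Then $\psi(h,r_v)$ is the sum of the $h$ smallest of the $h_v$ terms of $\psi(h_v,r_v)$, while $\omega_v$ is at least the mean of all these terms. Hence $\psi(h,r_v)\leq h\omega_v$. Taking for $h$ the degrees in $H-Y$, we obtain $\Psi'\leq w(H-Y)$. We apply Lemma~\ref{lem:weight} to each component $F$ of $H-Y$ and get
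$$\Psi'\leq\sum_F\frac{t(\lvert F\rvert-1)}2\leq t\sum_F\Big\lfloor\frac{\lvert F\rvert}2\Big\rfloor=t(\nu-\lvert Y\rvert),$$
as required.
\end{proof}

Put $z=y-\kappa\lvert Y\rvert$. As $\lvert Y\rvert\leq\nu$, Claim~\ref{cl:nu} gives $0<z\leq y$. It also gives
$$z^2-2y(\nu-\lvert Y\rvert)\geq z^2-\frac{23y^2}{60}+\frac{2y(y-z)}{\kappa}=\Big(z-\frac y\kappa\Big)^2+\Big(\frac2\kappa-\frac1{\kappa^2}-\frac{23}{60}\Big)y^2>0,$$
since $2/\kappa-1/\kappa^2>0.39>23/60$. By Claim~\ref{cl:rest} and~\eqref{eq:g}, we have $\Psi'<tz^2/(2y)\leq g(z)$. In particular, $\Psi'<g(y)$, so at least one edge of $H$ was deleted. The induction hypothesis gives $\gamma(H,R)\leq\kappa\lvert Y\rvert+z=y$, and~\eqref{eq:goal} follows.
\end{proof}

\subsection{Vertices with too few neighbors in \texorpdfstring{$B$}{B}}

If $\psi(h_v,r_v)$ is large, then it is cheaper to apply~\ref{mv:vertex} to $v$ at once. This leads to a bound which is quadratic in the degrees $h_v$.

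\begin{lemma}\label{lem:quadratic}
Every position satisfies
$$\gamma(H,R)\leq\frac72\sum_{v\in A}\frac{h_v(r_v+h_v)}{(r_v+1)(r_v+2)}+\frac32\lvert B\rvert.$$
\end{lemma}

\begin{proof}
Apply~\ref{mv:vertex} to all vertices $v$ with $\frac52\psi(h_v,r_v)>\kappa$. Their terms in $\Psi$ become zero, and no other term grows. By Lemma~\ref{lem:sparse}, it remains to check that all integers $h,r\geq 0$ satisfy
\begin{equation}\label{eq:numeric}
\min\Big\{\kappa,\frac52\psi(h,r)\Big\}\leq\frac{7h(r+h)}{2D},\qquad\text{where }D=(r+1)(r+2).
\end{equation}

Suppose first that $r\leq 13$. We have $\psi(h,r)=\sum_{i=0}^{h-1}u(r-i)$ and $h(r+h)=\sum_{i=0}^{h-1}(r+2i+1)$. So it suffices to show that
$$7(r+2i+1)\max\{r-i,5\}-5D\geq 0\qquad\text{for all }i\geq 0.$$
For $r\leq 5$, this follows from $D\leq 7(r+1)$. For $6\leq r\leq 13$, the left side is concave in $i$ on $[0,r-5]$ and increasing for $i\geq r-5$. Its values at $i=0$ and at $i=r-5$ are $2(r+1)(r-5)$ and $5(r-5)(13-r)$, and both are nonnegative.

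Now suppose that $r\geq 14$, and put $x=h/(r+\frac12)$. The ratios $r(r+\frac12)/D$ and $(r+\frac12)^2/D$ increase with $r$, and for $r=14$ they equal $203/240$ and $841/960$. So the right side of~\eqref{eq:numeric} is at least $2.96x+3.06x^2$. This exceeds $\kappa$ if $x\geq 0.82$. If $x<0.82$, then $h<r$, and
$$\psi(h,r)\leq\sum_{j=r-h+1}^r\frac1j\leq\int_{r-h+1/2}^{r+1/2}\frac{dz}{z}=-\ln(1-x)\leq x+1.34x^2.$$
The last inequality holds because $(-\ln(1-x)-x)/x^2=\frac12+\frac x3+\frac{x^2}4+\dotsb$ is increasing, and its value at $0.82$ is less than $1.34$. Hence $\frac52\psi(h,r)\leq 2.5x+3.35x^2\leq 2.96x+3.06x^2$, which proves~\eqref{eq:numeric}.
\end{proof}

\subsection{Cycles inside \texorpdfstring{$A$}{A}}

For $0<s\leq 1$, let
$$\Phi_s(H,R)=\frac72\sum_{v\in A}\Big(\frac{s\,h_v}{r_v+1}+\frac{s^2\,h_v(h_v-2)}{(r_v+1)(r_v+2)}\Big).$$
Lemma~\ref{lem:quadratic} says that $\gamma(H,R)\leq\Phi_1(H,R)+\frac32\lvert B\rvert$. Roughly speaking, the next lemma allows us to multiply all degrees of $H$ by $s$ at cost $\frac12\lvert A\rvert\ln(1/s)$.

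\begin{lemma}\label{lem:thin}
For every position and every $0<s\leq 1$, we have
$$\gamma(H,R)\leq\Phi_s(H,R)+\frac{\lvert A\rvert}2\ln\frac1s+\frac32\lvert B\rvert.$$
\end{lemma}

\begin{proof}
We use induction on $e(H)$, and we may assume that $H$ has an edge. The right side tends to infinity as $s\to 0$, so it attains its minimum on $(0,1]$. It suffices to prove the inequality for a minimizing $s$. If $s=1$, then it is Lemma~\ref{lem:quadratic}. Otherwise, the derivative with respect to $s$ vanishes, which means that
$$\sum_{v\in A}h_v\omega_v=\frac{\lvert A\rvert}2,\qquad\text{where}\qquad\omega_v=\frac72\Big(\frac{s}{r_v+1}+\frac{2s^2(h_v-2)}{(r_v+1)(r_v+2)}\Big).$$
As $2s\leq r_v+2$, we have $\omega_v\geq 0$ whenever $h_v\geq 1$. Give each edge $vv'$ of $H$ the weight $\omega_v+\omega_{v'}$. The total weight is $\lvert A\rvert/2$. By Lemma~\ref{lem:weight} with $t=1$, the graph $H$ has a cycle of weight greater than $1$ or an edge of weight greater than $1/2$.

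Replacing $h$ by $h-2$ lowers $h(h-2)$ by $4(h-2)$, and replacing $h$ by $h-1$ lowers it by $2h-3\geq 2(h-2)$. So deleting a cycle or an edge of $H$ lowers $\Phi_s$ by at least its weight. Thus there is a move which deletes at least one edge of $H$ and lowers $\Phi_s$ by at least its cost. We make this move and apply the induction hypothesis with the same $s$.
\end{proof}

\subsection{Choosing the set \texorpdfstring{$B$}{B}}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Put each vertex of $G$ into $B$ independently with probability $p=1/7$. Let $A=V(G)\setminus B$ and $H=G[A]$, and let $R$ consist of the edges of $G$ between $A$ and $B$.

Let $v$ be a vertex of degree $d$ in $G$, and condition on $v\in A$. Then $r_v$ is binomial with parameters $d$ and $p$, and $h_v=d-r_v$. As $(1-p)/p=6$, we have
\begin{align*}
\mathbb{E}\,\frac{h_v}{r_v+1}&=\sum_{r=0}^{d-1}\binom d{r+1}p^r(1-p)^{d-r}\leq 6,\\
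\mathbb{E}\,\frac{h_v(h_v-1)}{(r_v+1)(r_v+2)}&=\sum_{r=0}^{d-2}\binom d{r+2}p^r(1-p)^{d-r}\leq 36.
\end{align*}
We apply Lemma~\ref{lem:thin} with $s=1/50$ and use $h_v(h_v-2)\leq h_v(h_v-1)$. Since $\frac12\ln 50<1.96$, this gives
\begin{align*}
\mathbb{E}\big[\gamma(H,R)+\kappa\lvert B\rvert\big]&\leq\frac{6n}7\Big(\frac72\Big(\frac6{50}+\frac{36}{2500}\Big)+\frac12\ln 50\Big)+\frac n7\Big(\frac32+\kappa\Big)\\
&\leq\frac{6n}{7}\,(0.48+1.96)+0.85n\leq 2.95n.
\end{align*}
Fix a set $B$ with $\gamma(H,R)+\kappa\lvert B\rvert\leq 2.95n$, and fix a sequence of moves of cost $\gamma(H,R)$ which deletes all edges of $H$. Let $Z$ consist of $B$ and the vertices used in moves~\ref{mv:vertex}. The $k$ cycles used in moves~\ref{mv:cycle} are edge-disjoint. Each of the $m$ edges of $G-Z$ which lie on none of them is deleted by a move~\ref{mv:edge}. Hence $k+m/2+\kappa\lvert Z\setminus B\rvert\leq\gamma(H,R)$, and the theorem follows.
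\end{proof}

\section{Making a graph Eulerian}\label{sec:parity}

This section proves Theorem~\ref{thm:parity}. We use the standard uncrossing of cuts and the representation of the resulting family by a tree. Much finer information on such families is contained in the work of Seb\H{o}~\cite{sebo} and Frank~\cite{frank}, but a direct count is enough here.

Let $G$ be as in Theorem~\ref{thm:parity}, and let $\tau$ be the least number of edges whose deletion makes $G$ Eulerian. Among the families given by Theorem~\ref{thm:cuts}, choose a family $\mathcal{S}$ which minimizes $\sum_{S\in\mathcal{S}}\lvert S\rvert(n-\lvert S\rvert)$. Fix a vertex $v_0$. The complement of an odd set is odd, so we may assume that no member of $\mathcal{S}$ contains $v_0$.

Any two members $S$ and $S'$ of $\mathcal{S}$ are disjoint or nested. Indeed, suppose not. Either $S\cap S'$ and $S\cup S'$ are both odd, or $S\setminus S'$ and $S'\setminus S$ are both odd. Replace $S$ and $S'$ by these two odd sets. Then no pair of vertices is separated more often than before, and some pair is separated less often. This contradicts the choice of $\mathcal{S}$.

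So inclusion arranges $V(G)$ and the members of $\mathcal{S}$ into a rooted tree with $2\tau+1$ nodes, where equal members are placed one below another. Write $S_x$ for the set at the node $x$. The \emph{bag} $V_x$ consists of the vertices of $S_x$ which lie in the set of no child of $x$. The bags partition $V(G)$, and the bags of the root and of the leaves are nonempty. The number of members of $\mathcal{S}$ which separate a vertex of $V_x$ from a vertex of $V_y$ is the distance between $x$ and $y$ in the tree. Hence
\begin{equation}\label{eq:distance}
\text{adjacent vertices of $G$ lie in the bags of nodes at distance at most two.}
\end{equation}
Let $\mathcal{E}$ be the set of nodes whose bags are empty. Counting nodes and vertices gives
\begin{equation}\label{eq:count}
2\tau=n-1+\lvert\mathcal{E}\rvert-\sum_{x\notin\mathcal{E}}(\lvert V_x\rvert-1).
\end{equation}
Call a node $z\in\mathcal{E}$ \emph{terminal} if all its children are leaves.

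\begin{claim}\label{cl:child}
Every node $z\in\mathcal{E}$ which is not terminal has a child $x$ with $\lvert V_x\rvert\geq 2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:child}]
Let $x$ be a child of $z$ which is not a leaf. Then $S_x\setminus V_x$ is nonempty. By~\eqref{eq:distance}, every edge leaving this set ends in $V_x\cup V_z=V_x$. As $v_0\notin S_x$, the graph $G-V_x$ is disconnected. Since $G$ is $2$-connected, we have $\lvert V_x\rvert\geq 2$.
\end{proof}

The sets $S_z$ of the terminal nodes $z$ are pairwise disjoint and avoid $v_0$. So at most $(n-1)/12$ terminal nodes satisfy $\lvert S_z\rvert\geq 12$. We charge each of the other nodes $z\in\mathcal{E}$ to a node whose bag has at least two vertices.

If $z$ is not terminal, then we charge it to a child given by Claim~\ref{cl:child}. Each node receives at most one charge of this kind. If $z$ is terminal and $\lvert S_z\rvert\leq 11$, then we charge it to its parent $x$. By~\eqref{eq:distance}, every edge leaving $S_z$ ends in $V_x$, so $S_z$ is a nonempty union of components of $G-V_x$. As $G$ is $2$-connected and $n\geq 13$, this forces $\lvert V_x\rvert\geq 2$. By the assumption of Theorem~\ref{thm:parity} with $X=V_x$, the node $x$ receives at most $\lvert V_x\rvert-2$ charges of this second kind.

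Thus each node $x\notin\mathcal{E}$ receives at most $\lvert V_x\rvert-1$ charges in total. Now~\eqref{eq:count} gives
$$2\tau\leq n-1+\frac{n-1}{12},$$
and so $\tau\leq\frac{13}{24}(n-1)$. This proves Theorem~\ref{thm:parity}.

\section{Concluding remarks}\label{sec:conclusion}

The constant $C$ of Problem~\ref{prob:constant} is now known to satisfy $3/2\leq C\leq 9/2$. We have not determined it, and Theorem~\ref{thm:euler} falls short of Haj\'os' conjecture by a factor of $7.9$. The gluing argument in the proof of Theorem~\ref{thm:euler} shows that a bound of $(1/2+o(1))n$ cycles for all Eulerian graphs would already imply that conjecture in its exact form.

Our parameters can be tuned to give slightly smaller constants, but this alone cannot reach $3/2$. Lemma~\ref{lem:near} is allowed about $n$ cycles and Theorem~\ref{thm:parity} more than $n/2$ edges, before any cost from Section~\ref{sec:cover} is counted. The largest single term is $\frac12\lvert A\rvert\ln 50\approx 1.68n$, which comes from Lemma~\ref{lem:thin}. One reason for its size is that an $M$-cycle uses at least two edges of $R$ for each edge of $H$, so $H$ has to be made much sparser than $R$ first. Linking long paths of $H$, rather than single edges, seems to be the natural way to reduce it.

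\end{document}
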